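# Self-shrinkers desingularizing two orthogonal planes, and a counterexample to Ketover's entropy conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct embedded self-shrinkers in $\mathbb R^3$ with one conical end and unbounded genus $g$ that converge to two orthogonal planes. They arise as singularities of critical mean curvature flows, and their entropy is at most $2-g^{-1-o(1)}$. We also show that Ketover's doubled planes have entropy exponentially close to $2$. This disproves his conjecture that they minimize entropy in their genus.

## 1. Introduction

Write $X=(x,y,z)$. Let $(r,\theta,z)$ be cylindrical coordinates about the $z$-axis $Z$, and put
$$w=e^{-|X|^2/4},\qquad F(\Sigma)=\frac1{4\pi}\int_\Sigma w .$$
A *shrinker* is a properly embedded surface with $\vec H=-X^\perp/2$. Its entropy $\lambda(\Sigma)$ is the supremum of $F$ over its translates and dilates, and equals $F(\Sigma)$ [CM].

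**Previous results.** Sun and Wang [SW] proved that there is a shrinker of least entropy in each genus. Ketover [K] constructed a shrinker $K_g$ of every genus $g\ge1$ with $\lambda(K_g)<2$. As $g\to\infty$, $K_g$ converges to a plane of multiplicity two. Ilmanen and White [IW] independently constructed similar examples. As an analogue of Kusner's conjecture for the Willmore energy, Ketover proposed the following.

> **Conjecture** ([K, §1]). $K_g$ minimizes entropy among shrinkers of genus $g$.

To my knowledge, $\lambda(K_g)$ was the best upper bound for the least entropy in large genus. For comparison, the one-ended examples of [KKM], [N], [BNS] and [HMW] desingularize a sphere and a plane, and their entropy tends to $1+4/e$. The earlier desingularizations of shrinkers that I know of all take place along closed curves.

**New results.** Let $\mathcal C=\{|x|=|y|\}$, the union of two orthogonal planes.

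**Theorem A.** *There are connected shrinkers $\Xi_n$ of finite genus $g_n\to\infty$ with the following properties.*

1. *$\Xi_n$ has exactly one end, and this end is asymptotically conical.*
2. *$\Xi_n\to\mathcal C$ as varifolds, and smoothly with multiplicity one away from $Z$.*
3. *For each $\gamma>0$ and all large $n$, $\lambda(\Xi_n)\le 2-g_n^{-1-\gamma}$.*
4. *For every large $g$, some $\Xi_n$ has genus at least $g$ and entropy at most $2-g^{-100}$.*

By Lee and Zhao [LZ], every asymptotically conical shrinker models a singularity of the flow of a closed embedded surface. This applies to each $\Xi_n$.

**Theorem B.** *There is $c>0$ such that $\lambda(K_g)\ge2-e^{-cg}$ for all large $g$.*

**Corollary C.** *Ketover's conjecture is false for infinitely many $g$. Moreover, for every large $g$ there is a shrinker of genus at least $g$ with less entropy than $K_g$.*

The corollary is immediate from the two theorems. I do not prescribe the genus exactly, and I do not claim that the $\Xi_n$ are minimizers.

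**Method and credit.** The key idea comes from Hoffman, Martín and White [HMW]; see also [CS], [IW]. One flows a symmetric family of surfaces, finds a critical member by topology, and blows up its singularity. We use their group $G_1$. In [HMW] the genus grows with the symmetry group, and the families have at most one parameter. Here the group is fixed, the number of parameters grows, and the Borsuk–Ulam theorem replaces connectedness. The genus is then detected by a new entropy inequality, Proposition 5.1.

Several ingredients have precedents. Resolving two planes in alternating ways appears in Ilmanen's lectures [I3] and in Chu's families in $S^3$ [C]. The use of Borsuk–Ulam follows Gromov and Guth [G]. Sign conditions on the normal are used in [IW], and Allen–Cahn flows are combined with continuity arguments in [CG].

## 2. Preliminaries

We use Allard's theorems and the monotonicity formula as in [S]. Throughout, $c$ and $C$ denote positive constants that may change from line to line.

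On a shrinker of finite entropy with unit normal $\nu$, any vector field $Y$ such that $Y$ and $DY$ grow at most polynomially satisfies
$$\int_\Sigma\Big(\operatorname{div}Y-\nu\cdot DY\nu-\tfrac12X\cdot Y\Big)w=0.\tag{2.1}$$

### Weak shrinkers

An integral varifold $V$ *bounds $\Omega$ mod 2* if its multiplicity is odd exactly on the reduced boundary $\partial^*\Omega$, up to $\mathcal H^2$-null sets. By White [W2], this property passes to limits with locally bounded mass and first variation.

A *weak shrinker* is such a pair $(V,\Omega)$ with bounded area ratios and $\vec H=-X^\perp/2$.

**Lemma 2.1.** *Let $V$ be a stationary integral 2-varifold in $\mathbb R^3$ that bounds mod 2 and has density at most 2 at infinity. If $V$ is a cone, or is translation invariant along a line, then $V$ is a sum of at most two planes.*

*Proof.* If both conditions hold, $V$ consists of an even number of half-planes, at most four, whose conormals sum to zero. These conormals form opposite pairs, and the claim follows.

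Suppose $V$ is a cone that is not invariant along any line. Away from the vertex its density is less than 2, so its tangent cones there are multiplicity-one planes. By Allard's theorem the link is a disjoint union of great circles. Then $V$ is a plane, a contradiction.

Finally, suppose $V$ is invariant along a line. If it has a point of density 2, it is a cone about that point. Otherwise it is smooth, and so is a union of at most two parallel planes. ∎

**Lemma 2.2.** *Let $(V,\Omega)$ be a nonzero weak shrinker with $F(V)\le2$. Then $\lambda(V)=F(V)$, and one of the following holds:*

- *$V$ is a smooth connected shrinker $\Sigma=\partial\Omega$ of multiplicity one;*
- *$F(V)=2$ and $V$ is a sum of two planes through $0$.*

*Proof.* Apply Huisken's monotonicity formula [I2] to $\sqrt{-t}\,V$, starting from $t=-\infty$. This gives $\lambda(V)=F(V)$, and the density at any point $P$ is at most $F(V)$.

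If equality holds at $P$, the monotonicity integrand centered at $(P,-1)$ vanishes. That is, $X^\perp=\sqrt{-t}\,P^\perp$ on $V$ for almost every $t<-1$. Hence $X^\perp=0$ and $V$ is a stationary cone.

Lemma 2.1 and Allard's theorem now give the dichotomy. In the smooth case each component has $F\ge1$, with equality only for a plane through $0$. So there is only one component. ∎

### Weak flows

A *phase flow* with constant $\Lambda$ is a family $(\mu_t,\Omega_t)$ with the following properties.

- **(P1)** $\mu_t$ is an integral Brakke flow, and $\mu_t(B_R(P))\le\Lambda R^2$.
- **(P2)** $\mathcal H^2\llcorner\partial^*\Omega_t\le\mu_t$ for all $t$, and $\mu_t$ bounds $\Omega_t$ mod 2 for almost every $t$.
- **(P3)** $|(\Omega_s\triangle\Omega_t)\cap B_R(P)|\le\Lambda R^2|t-s|^{1/2}$ whenever $|t-s|\le R^2$.

This class is invariant under translations and parabolic dilations. It is sequentially compact, by Brakke's compactness theorem, BV compactness and [W2].

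For $t<0$, let $\hat\mu_t$ and $\hat\Omega_t$ denote the dilates by $(-t)^{-1/2}$. By Huisken's formula, $F(\hat\mu_t)$ is nonincreasing. If it is constant, then $\hat\mu_t$ is a fixed varifold with $\vec H=-X^\perp/2$ [I2]. In that case (P2) determines $\hat\Omega_t$ up to complement, and (P3) makes it constant. So $(\hat\mu_t,\hat\Omega_t)$ is a fixed weak shrinker. In particular, tangent flows give weak shrinkers.

Brakke flows need not depend continuously on their initial data. We therefore use the Allen–Cahn approximation
$$\partial_tu=\Delta u+\varepsilon^{-2}(u-u^3),\qquad u(\cdot,-1)=\tau(f_\varepsilon/\varepsilon),\qquad \tau(s)=\tanh(s/\sqrt2).\tag{2.2}$$
Assume $|\nabla f_\varepsilon|\le1$ and $\varepsilon^{j-1}|\nabla^jf_\varepsilon|\le C_j$. The normalized initial energy measure is then at most
$$\eta_\varepsilon=\frac1{\sigma\varepsilon}\,\tau'(f_\varepsilon/\varepsilon)^2\,dX,\qquad\sigma=\int_{\mathbb R}\tau'^2 .$$

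**Convergence theorem** (Ilmanen [I1], Tonegawa [T], Takasao–Tonegawa [TT]). *Suppose $\eta_\varepsilon(B_R(P))\le C_0R^2$ for all balls. Along a subsequence $\varepsilon\to0$, the energy measures converge to measures $\mu_t$, and $u(\cdot,t)\to2\chi_{\Omega_t}-1$ in $L^1_{\rm loc}$ for each $t\in[-1,0)$. The pair $(\mu_t,\Omega_t)$ is a phase flow on $(-1,0)$ with $\Lambda=\Lambda(C_0)$. Property (P3) holds down to $t=-1$, and $F(\hat\mu_t)\le\limsup F(\eta_\varepsilon)$.*

Brakke's inequality and the monotonicity formula are in [I1], and integrality is in [T]. For the properties of $\Omega_t$, including parity, see [TT, §2.3]. Their proofs are local once the area ratios are bounded.

## 3. Critical flows

Call $u:\mathbb R^3\to[-1,1]$ *admissible* if:

- **(A1)** $u$ is even in $x$ and in $y$;
- **(A2)** $u$ is nondecreasing in $|x|$ and nonincreasing in $|y|$;
- **(A3)** $u(y,x,-z)=-u(x,y,z)$.

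A set $\Omega$ is admissible if $2\chi_\Omega-1$ is admissible, up to null sets. Admissibility is preserved by dilations and by $L^1_{\rm loc}$ limits. The basic example is $\Omega_*=\{|x|>|y|\}$, whose boundary is $\mathcal C$. Put
$$d(\Omega)=\int_{\Omega\triangle\Omega_*}w\,dX,\qquad Ju(x,y,z)=u(x,y,-z).$$

Equation (2.2) preserves admissibility. To see this, write it as
$$\partial_tu=(\Delta-2\varepsilon^{-2})u+\varepsilon^{-2}(3u-u^3).$$
The heat semigroup preserves (A1)–(A3), and $3u-u^3$ is odd and nondecreasing on $[-1,1]$. So all Picard iterates of the Duhamel formula are admissible.

Fix a large integer $n$, and tile $[-n,n]^3$ by $N=8n^6$ cubes $Q$ of side $1/n$.

**Lemma 3.1.** *Let $\Omega$ be admissible with $F(\partial^*\Omega)\le2$, and let $u=2\chi_\Omega-1$. If $\int_Q(u-Ju)=0$ for every cube $Q$, then $F(\partial^*\Omega)\ge2-Cn^{-1/2}$.*

*Proof.* By (A3), $Ju(x,y,z)=-u(y,x,z)$. So (A2) gives $u+Ju\ge0$ on $\Omega_*$ and $u+Ju\le0$ on its complement. Hence $|u-Ju|=2$ on $\Omega\triangle\Omega_*$.

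The weight $w$ varies by a bounded factor on each cube. The BV Poincaré inequality for $u-Ju$ on the cubes, together with the Gaussian decay outside them, gives $d(\Omega)\le C/n$.

Let $Y=\zeta(r)\sin(2\theta)\,e_\theta$. Here $0\le\zeta\le1$ is smooth, vanishes for $r\le\delta$, and equals $1$ for $r\ge2\delta$. On $\mathcal C$, the field $Y$ is $\zeta$ times the outward normal of $\Omega_*$. Also $|\operatorname{div}(wY)|\le Cw/\delta$. Therefore
$$4\pi F(\partial^*\Omega)\ge\int_\Omega\operatorname{div}(wY)\ge8\pi-C\delta-\frac C{n\delta}.$$
Take $\delta=n^{-1/2}$. ∎

**Proposition 3.2.** *For every large $n$ there is a phase flow $(\mu^n_t,\Omega^n_t)$ on $(-1,0)$, with admissible sets and with $\Lambda$ independent of $n$, such that*
$$2-Cn^{-1/2}\le F(\hat\mu^n_t)\le2-cn^{-30}\qquad(-1<t<0).\tag{3.1}$$
*Property (P3) holds down to $t=-1$, and $d(\Omega^n_{-1})\to0$ as $n\to\infty$.*

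*Proof.* **The family.** Fix a nonzero $\psi\in C_c^\infty(0,1)$ with $\psi\ge0$. For $a$ in the unit sphere $S^N$, let $h_a$ be the odd function with
$$h_a(z)=N^{-4}\sum_{i=0}^Na_i\,\psi\big((N+1)z-i\big)\qquad(z\ge0).$$
The summands have disjoint supports in $[0,1]$. Thus
$$|h_a|\le CN^{-4},\qquad\int|h_a|\ge cN^{-5},\qquad|h_a'|\le\kappa:=CN^{-3}.$$
For small $\varepsilon$, let $u^{a,\varepsilon}$ solve (2.2) with
$$f_\varepsilon=\frac{\sqrt{x^2+\varepsilon^2}-\sqrt{y^2+\varepsilon^2}-h_a(z)}{\sqrt{2+\kappa^2}}.$$
These solutions are admissible and depend continuously on $a$. They satisfy $u^{-a,\varepsilon}=Ju^{a,\varepsilon}$.

**The upper bound.** We have $|f_\varepsilon-f_0|\le\varepsilon$. So the density of $\eta_\varepsilon$ has uniformly bounded integral along every line parallel to the $x$-axis or the $y$-axis. This gives $\eta_\varepsilon(B_R(P))\le C_0R^2$, and it shows that no mass concentrates on $\{xy=0\}$.

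In the quadrant $x,y>0$, use the coordinates $s=(x+y)/\sqrt2$ and $(x-y)/\sqrt2$. As $\varepsilon\to0$, uniformly in $a$,
$$F(\eta_\varepsilon)\to\frac{\sqrt{1+\kappa^2/2}}{\pi}\int_{\mathbb R}\int_{|h_a|/\sqrt2}^\infty e^{-(s^2+h_a^2/2+z^2)/4}\,ds\,dz .$$
This is at most $(1+CN^{-6})(2-cN^{-5})\le2-c'n^{-30}$. So every limit flow of the family satisfies the upper bound in (3.1).

**The critical member.** Fix $t_0\in(-1,0)$. The map
$$S^N\to\mathbb R^N,\qquad a\mapsto\Big(\int_Q(u^{a,\varepsilon}-Ju^{a,\varepsilon})(\sqrt{-t_0}\,X,t_0)\,dX\Big)_Q$$
is continuous and odd. By the Borsuk–Ulam theorem it vanishes at some $a=a(\varepsilon,t_0)$.

Let $\varepsilon\to0$ along a subsequence. We obtain a phase flow for which $\hat\Omega_{t_0}$ satisfies the hypotheses of Lemma 3.1. By (P2) and monotonicity, the lower bound in (3.1) holds for $t\le t_0$.

Now let $t_0\uparrow0$ and pass to a subsequential limit. The limit satisfies (3.1), and its initial set is $\{|x|-|y|>h_a(z)\}$ for some $a\in S^N$. ∎

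## 4. The shape of admissible shrinkers

In this section $\Sigma=\partial\Omega$ is a smooth shrinker, $\Omega$ is open and admissible, and $1<F(\Sigma)\le2$. Let $\nu$ point into $\Omega$. Call the planes $\{x=0\}$ and $\{y=0\}$ the *walls*, and put
$$S=\Sigma\cap\{x\ge0,\ y\ge0\}.$$
By (A1), $\Sigma$ meets the walls and $Z$ orthogonally. By (A3), it contains the lines $\{x=\pm y,\ z=0\}$.

We claim that
$$\nu_x>0\ \text{ where }x>0,\qquad\nu_y<0\ \text{ where }y>0.\tag{4.1}$$
The weak inequalities follow from (A2). Each component of $\nu$ solves $\Delta f-\frac12X\cdot\nabla f+|A|^2f=0$. If one inequality were not strict, the strong maximum principle and analyticity would make that component vanish identically. By (A3) the other would vanish too. Then $\Sigma$ would be a plane, contrary to $F>1$.

In particular, $\nu\cdot e_\theta<0$ in the open quadrant. By (A2), $\chi_\Omega$ is nonincreasing along each quarter circle on which $r>0$ and $z$ are fixed. So each closed quarter circle meets $S$ at most once.

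Let $\Pi=\{(r,z):r>0\}$. It follows that there is a continuous function $\vartheta:\Pi\to[-\frac\pi4,\frac\pi4]$ such that, in the open quadrant,
$$\Omega=\{\theta<\tfrac\pi4+\vartheta(r,z)\}.$$
It is smooth on $U=\{|\vartheta|<\pi/4\}$, and the interior of $S$ is its graph over $U$. Over each point of $\Gamma=\Pi\cap\partial U$ there is a point of $S$ on a wall. Also $\vartheta(r,0)=0$.

Put $p=r|\nabla\vartheta|$ on $U$, and $p=0$ elsewhere. The area element of $S$ is $\sqrt{1+p^2}\,dr\,dz$, so $\vartheta\in W^{1,1}_{\rm loc}(\Pi)$. The shrinker equation becomes
$$\operatorname{div}\Big(\frac{w\,r^2\nabla\vartheta}{\sqrt{1+p^2}}\Big)=0\quad\text{in }U.\tag{4.2}$$

**Proposition 4.1.** *If $F(\Sigma)<2$, then $\Sigma$ is asymptotically conical and has one end. The number $k=\#(\Sigma\cap Z)$ is finite, and $\Sigma$ has genus $(k-1)/2$.*

*Proof.* **Behavior at infinity.** Consider a tangent flow to $\sqrt{-t}\,\Sigma$ at $(P,0)$, where $P\ne0$. It is given by a subsequential limit $(\Sigma',\Omega')$ of $(\Sigma-sP,\Omega-sP)$ as $s\to\infty$. This is a weak shrinker that is invariant along $P$ and has $F<2$. By Lemma 2.2 and the classification of embedded shrinking curves, $\Sigma'$ is empty, a plane, or a round cylinder with axis $\mathbb RP$.

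Suppose $\Sigma'$ is a cylinder and $P$ has nonzero $x$-coordinate. Then $\Omega'$ is monotone under translations in $x$, so the axis is the $x$-axis. Monotonicity in $|y|$ makes $\Omega'$ the solid cylinder. Monotonicity in $|x|$ gives $\Omega\subset\Omega'$. This contradicts (A3), because $\Omega$ and a rotated copy of it fill $\mathbb R^3$ up to a null set. The case of nonzero $y$-coordinate is equivalent by (A3).

If $P\in Z$, then $\Omega'$ satisfies (A1) and (A2). No region bounded by a cylinder about $Z$, or by a plane containing $Z$, does so. Hence $\Sigma'$ is empty.

By the local regularity theorem [W1], the flow is smooth up to time $0$ away from the origin. Thus $\Sigma$ is asymptotically conical, and its cone misses $Z\setminus\{0\}$. So $k$ is finite. It is odd by (A3).

**Topology.** Fix a height $z_0\in z(S)$. By (4.1), each component of $S\cap\{z=z_0\}$ in the open quadrant is a curve along which $x$ and $y$ both increase strictly. It starts on the boundary of the quadrant and goes to infinity. Since a quarter circle meets $S$ at most once, there is at most one such curve.

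Every point of $\partial S$ at height $z_0$ is the endpoint of such a curve. Off $Z$, this follows from (4.1) and orthogonality to the walls. Near a point of $Z$, write $\Sigma$ as $z=z_0+f(x,y)$. By (4.1), $f(x,0)$ and $f(0,y)$ have opposite signs, so $f$ vanishes on every small quarter circle.

Hence $z$ maps the 1-manifold $\partial S$ bijectively, and so homeomorphically, onto the interval $z(S)$. The coordinates $(z,r)$ then identify $S$ with a closed half-plane. Its boundary is cut by the $k$ points of $Z$ into $k+1$ arcs, which lie alternately in the two walls.

The surface $\Sigma$ consists of four copies of $S$. Since $k$ is odd, the two unbounded arcs lie in different walls, so $\Sigma$ has one end. It retracts onto a graph with $k$ vertices and $2(k-1)$ edges. Therefore $1-2\operatorname{genus}(\Sigma)=2-k$. ∎

## 5. The entropy gap

**Proposition 5.1.** *For each sufficiently small $\gamma\in(0,\frac12]$ there are $\delta_0,c>0$ with the following property. Let $\Sigma=\partial\Omega$ be a smooth shrinker with $\Omega$ admissible, $F(\Sigma)\le2$ and $d(\Omega)\le\delta_0$. Then $F(\Sigma)<2$ and*
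$$2-F(\Sigma)\ge c\,k^{-1-\gamma},\qquad k=\#(\Sigma\cap Z).$$

*Proof.* It suffices to consider a sequence with $d(\Omega)\to0$ and prove the conclusion for its late terms, with $c$ independent of the sequence. We omit the index.

Any limit of the area measures dominates $\mathcal H^2\llcorner\mathcal C$ and has $F\le2=F(\mathcal C)$. So $\Sigma\to\mathcal C$ as varifolds, and locally in Hausdorff distance. Since $\lambda(\Sigma)\le2$, all area ratios are uniformly bounded.

Put $\rho=\min(r,1)$. For $A\subset\Pi$ define
$$m=\vartheta^2+\frac{p^2}{\sqrt{1+p^2}},\qquad I(A)=\int_A\rho^\gamma m\,w\,dr\,dz,\qquad E=\int_Se^{-r^2/4}\nu_z^2\,w .$$
Write $I=I(\Pi)$. Both $I$ and $E$ are finite, and $E>0$ because $\nu$ is vertical at the origin. We will prove
$$\pi(2-F(\Sigma))\ge E-CI,\qquad I=o(1)E,\qquad I\ge ck^{-1-\gamma}.\tag{5.1}$$
The first two estimates give $F(\Sigma)<2$, so $k$ is finite by Proposition 4.1. All three together give the proposition.

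**Step 1: the first estimate.** Let $\omega(r)=(1-r^2)e^{-r^2/4}$. Taking $Y=e^{-r^2/4}(x,y,0)$ in (2.1) gives
$$\int_S\Big(\omega+e^{-r^2/4}\big(\nu_z^2+\tfrac12r^2(\nu\cdot e_r)^2\big)\Big)w=0 .$$
Hence $\int_S\omega w\le-E$. We also have
$$\int_\Pi w=2\pi,\qquad\int_\Pi\omega w=0,\qquad0\le1-\omega\le C\rho^2,\qquad\sqrt{1+p^2}\le1+m.$$
Therefore
$$\pi F(\Sigma)=\int_S\omega w+\int_U(1-\omega)w\sqrt{1+p^2}\le-E+2\pi+CI.$$

**Step 2: a Hardy inequality.** We show that, with $C_1$ independent of $\gamma$,
$$\int_\Pi\rho^\gamma\vartheta^2w\le C_1\int_\Pi\rho^\gamma\frac{p^2}{\sqrt{1+p^2}}\,w.\tag{5.2}$$
Let $f=\vartheta^2$. Since $f(r,0)=0$ and $\int_s^\infty e^{-z^2/4}dz\le\sqrt\pi e^{-s^2/4}$ for $s\ge0$,
$$\int fe^{-z^2/4}dz\le\sqrt\pi\int|f_z|e^{-z^2/4}dz .$$
Use this for $r\ge1$. For $r\le1$, the fundamental theorem of calculus gives
$$\int_0^1r^\gamma f\,dr\le\int_1^2f\,dr+\int_0^2\rho^{1+\gamma}|f_r|\,dr .$$
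Together these yield $\int\rho^\gamma\vartheta^2w\le C\int\rho^\gamma|\vartheta|p\,w$. Since $\vartheta$ is bounded, $|\vartheta|p\le\delta\vartheta^2+C_\delta p^2/\sqrt{1+p^2}$ for every $\delta>0$. Absorbing the first term proves (5.2).

**Step 3: reduction to the walls.** For $\ell=1,\frac12,\frac14,\dots$, choose a maximal $(\ell/10)$-separated subset of
$$\{q\in\Gamma:\ell\le\rho(q)<2\ell\}.$$
Call its elements $q=(r_q,z_q)$ *net points of scale $\ell$*. For each net point, choose a cutoff $0\le\zeta_q\le1$ that vanishes on the disc $B(q,\ell/5)$, equals $1$ outside $B(q,\ell/2)$, and has gradient at most $C/\ell$. Then $\zeta=\min_q\zeta_q$ vanishes near $\Gamma$.

Test (4.2) with $\vartheta\zeta^2\rho^\gamma$ on $U$. Additional cutoffs at $r=0$ and at infinity produce errors that tend to zero. Cauchy–Schwarz gives
$$\int\zeta^2\rho^\gamma\frac{p^2}{\sqrt{1+p^2}}\,w\le2\gamma^2\int\rho^\gamma\vartheta^2w+8\int\rho^\gamma\vartheta^2r^2|\nabla\zeta|^2w .$$
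Assume $4C_1\gamma^2\le1$. Then (5.2) lets us absorb the first term on the right, after adding the integral over $\{\zeta<1\}$ to both sides.

The remaining terms are supported in the discs $B(q,\ell/2)$. On such a disc, $\rho\le3\ell$ and $w\le e^{\ell|q|}w(q)$. By the area bound, the integral of $m+r^2|\nabla\zeta_q|^2$ over it is at most $C(1+r_q)^2\ell^2$. Finally, $1+r_q\le2e^{\ell|q|}$. Hence
$$I\le C_2\sum_qb_q,\qquad b_q=\ell^{2+\gamma}e^{3\ell|q|}w(q).\tag{5.3}$$
We split the sum according to whether $\ell|q|\ge M$, for a large constant $M$.

**Step 4: net points with $\ell|q|\ge M$.** Here we follow the flow backward in time, to a place where the weight is much larger.

Let $P\in S$ be the wall point over $q$, and let $s=\beta\ell^2$. Huisken's formula at $(P,-1)$ gives
$$\frac1{4\pi s}\int_{\sqrt{1+s}\,\Sigma}e^{-|X-P|^2/4s}\ge1 .$$
If $\beta$ is a small absolute constant, the part outside $B(P,\ell/10)$ contributes at most $1/2$. By reflection symmetry, $S$ therefore has area at least $c\ell^2$ in the ball $(1+s)^{-1/2}B(P,\ell/10)$.

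This part of $S$ lies over the disc $A_q=(1+s)^{-1/2}B(q,\ell/10)$. It is within angle $\arcsin(1/10)$ of a wall. So on it $|\vartheta|\ge\pi/8$, and hence $m\ge c\sqrt{1+p^2}$. On $A_q$ we have
$$\ell/2\le\rho\le3\ell,\qquad w\ge c\,w(q)\exp\big(\beta\ell^2|q|^2/8-\ell|q|\big).$$
Consequently
$$b_q\le C\exp\big(4\ell|q|-\beta\ell^2|q|^2/8\big)\,I(A_q).$$
The discs $A_q$ have bounded overlap. Within one scale this follows from separation, and across scales it follows from the bounds on $\rho$. Fix $M$ so large that these net points contribute at most $I/4$ to the right side of (5.3).

**Step 5: net points with $\ell|q|<M$.** Let $\ell_*$ be the largest scale of these points. Since $\Sigma\to\mathcal C$ and $\mathcal C$ meets the walls only along $Z$, we have $\ell_*\to0$.

*Claim.* For each $K\ge10$ there is $L$ such that, late in the sequence, each of these net points satisfies at least one of the following:

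- (i) $\displaystyle\int_{\Sigma\cap B(z_qe_3,L\ell)}\nu_z^2\ge\ell^2/L$;
- (ii) $|\vartheta|\ge\pi/8$ on $R_q=[K\ell,2K\ell]\times[z_q-\ell,z_q+\ell]$.

Suppose both fail along a subsequence with $L\to\infty$. The surfaces $(\Sigma-z_qe_3)/\ell$ satisfy
$$|\vec H|\le\tfrac12M|\nu_z|+\tfrac12\ell^2|X|.$$
So they subconverge, as varifolds and locally in Hausdorff distance, to a stationary integral varifold $V$ with $\nu_z=0$. It bounds mod 2, is invariant along $Z$, and has density at most 2 at infinity. By Lemma 2.1 it consists of at most two vertical planes.

The limit is symmetric in both walls. It contains a wall point, say $(b,0,0)$ with $1\le b\le2$. Any vertical plane through this point other than $\{x=b\}$ and $\{y=0\}$ has four distinct images under the reflections. It follows that
$$\operatorname{spt}V\subset\{|x|=b\}\cup\{xy=0\}.$$
This set misses $\{K\le r\le2K,\ |\theta-\pi/4|\le\pi/8\}$. So (ii) holds eventually, a contradiction. The claim is proved.

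In case (ii), once $K\ell_*\le1$, we have $w\ge c_Mw(q)$ on $R_q$. Hence $b_q\le C_MK^{-1}I(R_q)$. The overlap of the rectangles is bounded independently of $K$. Fix $K$ so that these points contribute at most $I/4$ to (5.3). This also fixes $L$.

In case (i), once $L\ell_*\le1$,
$$b_q\le C_{M,L}\,\ell^\gamma\int_{\Sigma\cap B(z_qe_3,L\ell)}e^{-r^2/4}\nu_z^2\,w .$$
At each scale these balls overlap at most $C_L$ times. Summing over the dyadic scales $\ell\le\ell_*$, we obtain from (5.3)
$$I\le\tfrac12I+C\ell_*^\gamma E.$$
This is the second estimate in (5.1).

**Step 6: the third estimate.** Divide $[0,1]\subset Z$ into $2k$ intervals of length $\ell=1/(2k)$. At least $k$ of their interiors $T$ miss $\Sigma$. By (A2), at heights in such a $T$, the surface $S$ misses one of the walls. Suppose it misses $\{x=0\}$; in the other case exchange $x$ and $y$.

Let $Y=\phi e_1$, where $\phi\ge0$ is a standard bump function at scale $\ell$, supported in the ball with diameter $T$. Let $\Phi(X,\nu)$ be the integrand in (2.1), including the factor $w$. Since $S$ meets $\{y=0\}$ orthogonally, $\int_S\Phi=0$. On the half-plane $\{\theta=\pi/4\}$, however, the divergence theorem gives
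$$\int\Phi=-\frac1{\sqrt2}\int_Z\phi w\le-c\ell .$$

Compare these two integrals over the square $A_T=(0,\ell)\times T\subset\Pi$. We have $|\Phi|+|\partial_\nu\Phi|+\ell|\partial_X\Phi|\le C/\ell$. Over $U$, the positions differ by at most $\ell|\vartheta|$, the tangent planes by $C(|\vartheta|+p)$, and the area elements by $p$. Off $U$ we have $|\vartheta|=\pi/4$. Thus
$$\int_{A_T}(|\vartheta|+p)\ge c\ell^2 .$$
Since $|\vartheta|+p\le\delta+C_\delta m$ for every $\delta>0$, it follows that $\int_{A_T}m\ge c\ell^2$.

By the area bound, the part of $A_T$ with $r<\delta\ell$ contributes at most $C\delta\ell^2$. Taking $\delta$ small gives $I(A_T)\ge c\ell^{2+\gamma}$. Summing over the intervals $T$ completes the proof. ∎

**Corollary 5.2.** *Fix $\gamma$ and $\delta_0$ as in Proposition 5.1. If $(V,\Omega)$ is a weak shrinker with $\Omega$ admissible, $F(V)=2$ and $d(\Omega)\le\delta_0$, then $\Omega=\Omega_*$.*

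*Proof.* By Proposition 5.1 and Lemma 2.2, $V$ is a sum of two planes through $0$. By (A3), $\Omega$ has half of the total Gaussian volume. So the planes are orthogonal, and $\Omega$ is a pair of opposite wedges. Their common line is invariant under the symmetries in (A1) and (A3), so it is $Z$. Now (A1) and (A2) give $\Omega=\Omega_*$. ∎

## 6. Proof of Theorem A

We first show that the critical flows of Proposition 3.2 stay near $\mathcal C$:
$$\sup_{-1\le t<0}d(\hat\Omega^n_t)\to0\qquad(n\to\infty).\tag{6.1}$$
Suppose not. By continuity in $t$, there are $\delta\in(0,\delta_0]$ and, along a subsequence, times $t_n$ with $d(\hat\Omega^n_{t_n})=\delta$. By (P3) and $d(\Omega^n_{-1})\to0$, the times $t_n$ stay away from $-1$.

Rescale parabolically so that $t_n$ becomes $-1$, and pass to a limit on an interval $(-1-c,0)$. By (3.1), the limit has $F(\hat\mu_t)\equiv2$. It is therefore a weak shrinker with $\Omega$ admissible and $d(\Omega)=\delta$. This contradicts Corollary 5.2, and (6.1) follows.

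Let $(\Xi_n,\Omega_n)$ be the weak shrinker given by a tangent flow to the $n$-th flow at $(0,0)$. Then $\Omega_n$ is admissible, $d(\Omega_n)\to0$, and
$$2-Cn^{-1/2}\le F(\Xi_n)\le2-cn^{-30}.\tag{6.2}$$
By Lemma 2.2, $\Xi_n$ is smooth and connected, with multiplicity one. Proposition 4.1 gives (1), and shows that $k=2g_n+1$.

As at the start of the proof of Proposition 5.1, $\Xi_n\to\mathcal C$ as varifolds. Allard's theorem then gives (2).

Proposition 5.1 and (6.2) give $c(2g_n+1)^{-3/2}\le Cn^{-1/2}$. So $g_n\ge cn^{1/3}$ for large $n$, and $g_n\to\infty$. Statement (3) follows from Proposition 5.1, applied with an exponent smaller than the given $\gamma$.

For (4), take $n=\lceil(g/c)^3\rceil$. Then $g_n\ge g$, and (6.2) gives $\lambda(\Xi_n)\le2-c'g^{-90}$. ∎

## 7. Proof of Theorem B

Let $P_0=\{z=0\}$. We use only the following properties of $K_g$, from [K, Theorem 1.1].

- $\lambda(K_g)<2$, and $K_g\to2P_0$ as varifolds.
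- $K_g$ is invariant under $z\mapsto-z$ and under rotation about $Z$ by $2\pi/(g+1)$.
- Every subsequence has a further subsequence and a radius $r_0>0$ such that, over compact subsets of $P_0\setminus\{r=r_0\}$, $K_g$ consists of two graphs converging smoothly to $P_0$.

Suppose Theorem B is false. Pass to a subsequence $\Sigma=K_g$ that has the last property and satisfies
$$2-F(\Sigma)\ge e^{-o(g)}.\tag{7.1}$$
Constants may now depend on this subsequence. By symmetry and embeddedness, the two graphs are $z=\pm u_g$ with $u_g>0$. Put $N_\delta=\{|r-r_0|<\delta,\ |z|<1\}$. For fixed $\delta$ and large $g$, the area of $\Sigma\cap N_\delta$ is at most $C\delta$.

**Step 1: the limiting profile.** Let $\alpha^2=\int_\Sigma z^2w$, so that $\alpha\to0$. On $\Sigma$ we have $\Delta z-\frac12X\cdot\nabla z=-\frac12z$. This equation, and (2.1) with $Y=z^2X$, give
$$\int_\Sigma|\nabla z|^2w=\tfrac12\alpha^2,\qquad\int_\Sigma z^2|X|^2w\le C\alpha^2.\tag{7.2}$$
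Also $\Delta z^2\ge-(1+|X|^2/8)z^2$. The mean value inequality therefore gives $|z|\le C_R\alpha$ on $\Sigma\cap B_R$.

After passing to a subsequence, $u_g/\alpha$ converges smoothly off the circle $\{r=r_0\}$ to a locally bounded radial function $\varphi\ge0$. There it solves
$$\varphi''+\Big(\frac1r-\frac r2\Big)\varphi'+\frac12\varphi=0.\tag{7.3}$$
The bounds above prevent loss of $L^2$ mass at the circle or at infinity. So $2\int_{P_0}\varphi^2w=1$. Since (7.3) is regular at $r_0$, both $\varphi$ and $\varphi'$ have one-sided limits there.

Solutions of $\Delta f-\frac12X\cdot\nabla f+\frac12f=0$ on all of $P_0$ that lie in Gaussian $L^2$ are linear. We record the consequence:

(∗) No nonzero radial solution of (7.3) is smooth on all of $P_0$ and lies in Gaussian $L^2$.

**Step 2: $|F(\Sigma)-2|\le C\alpha^2$.** For $Y=\zeta(r)e^{r^2/4}r^{-1}e_r$, identity (2.1) reads
$$\int_\Sigma\frac{e^{r^2/4}\zeta'}r\,w=\int_\Sigma(\nu\cdot DY\nu)\,w,\qquad|\nu\cdot DY\nu|\le|DY|\,|\nabla z|^2.\tag{7.4}$$
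Take $\zeta=2(1-e^{-r^2/4})-2\zeta_0$, where $\zeta_0$ rises smoothly from $0$ to $1$ within $[r_0/4,r_0/2]$. Then $Y$ is smooth and $DY$ is bounded. By (7.2),
$$4\pi F(\Sigma)=\int_\Sigma\frac{2e^{r^2/4}\zeta_0'}r\,w+O(\alpha^2).$$
In the last integral, the part with $|z|\ge1$ contributes $O(\alpha^2)$, and each graph contributes $4\pi+O(\alpha^2)$. This proves the claim. With (7.1) it gives
$$\log(1/\alpha)=o(g).\tag{7.5}$$

In the next two steps, $\zeta$ is a smooth bump supported in $|r-r_0|<\delta$. It equals $1$ near $r_0$ and is monotone on each side.

**Step 3: $\varphi$ is continuous at $r_0$.** Apply the divergence theorem to $\zeta e_r/r$ on the part of $N_\delta$ that lies on the same side of $\Sigma$ as the origin. This region lies in a thin slab, and over the support of $\zeta'$ it is $\{|z|<u_g\}$. Hence
$$\Big|\iint2u_g\zeta'\,dr\,d\theta\Big|\le C\int_{\Sigma\cap N_\delta}|\nabla z|\le C\delta^{1/2}\alpha .$$
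Divide by $\alpha$, let $g\to\infty$, and then let $\delta\to0$.

**Step 4: $\varphi(r_0)>0$.** Suppose $\varphi(r_0)=0$. Then $\varphi\le C|r-r_0|$ near the circle. Caccioppoli's inequality for $z$ gives, for small $\delta'$,
$$\limsup_{g\to\infty}\alpha^{-2}\int_{\Sigma\cap N_{\delta'}}|\nabla z|^2\le\frac C{\delta'^2}\int_{|r-r_0|<2\delta'}\varphi^2\,dr\le C\delta'.$$
So no part of the normalized Dirichlet energy concentrates on the circle.

Apply (7.4) with the bump $\zeta$, cutting $Y$ off in $\frac12<|z|<1$, where its support misses $\Sigma$. On the graphs,
$$w\,dA=e^{-r^2/4}\Big(1+\tfrac12|\nabla u_g|^2-\tfrac14u_g^2+O(\alpha^4)\Big)r\,dr\,d\theta .$$
The term of order zero drops out because $\int\zeta'=0$. Dividing by $\alpha^2$ and passing to the limit gives
$$\int\zeta'\Big(\tfrac12\varphi'^2-\tfrac14\varphi^2\Big)dr=\int\zeta'\varphi'^2\,dr+O(\delta).$$
Letting $\delta\to0$, we get $|\varphi'(r_0-)|=|\varphi'(r_0+)|$. Since $\varphi\ge0$ vanishes at $r_0$, these two derivatives are negatives of each other. The function equal to $\varphi$ inside the circle and to $-\varphi$ outside is then a smooth solution. This contradicts (∗).

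**Step 5: the necks force $\alpha$ to be exponentially small.** Suppose $\Sigma$ missed $P_0\cap B_{2r_0}$ along a subsequence. Its upper half would then converge in that ball with multiplicity one, hence smoothly. So $\varphi$ would be smooth across the circle, contrary to (∗). Thus there are points $P\in\Sigma\cap P_0$ approaching the circle.

Let $b=\varphi(r_0)/2$, and set
$$f=\Big(1-\frac{|z|}{b\alpha}\Big)_+,\qquad s_0=\frac{b\alpha}2 .$$
By (7.2), $\int_\Sigma|\nabla f|^2w\le C$. The rotational symmetry then gives
$$\int_{\Sigma\cap B(P,s)}|\nabla f|^2\le C\max(s,1/g)\qquad(s\le r_0/4).\tag{7.6}$$

We have $f\ge1/2$ on $B(P,s_0)$. For small $R$, the monotonicity formula with weight $f$ [S, §§17–18] gives
$$c\le\frac1{s_0^2}\int_{\Sigma\cap B(P,s_0)}f\le\frac C{R^2}\int_{\Sigma\cap B(P,R)}f+C\int_{\Sigma\cap B(P,R)}\frac{|\nabla f|}{\max(|X-P|,s_0)},$$
with constants independent of $R$ and $g$.

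Take $R$ so small that $\varphi>b$ for $|r-r_0|\le2R$. For each $\delta$, the function $f$ eventually vanishes on $\Sigma\cap B(P,R)\setminus N_\delta$. So the first term on the right tends to zero.

Split the second integral into the ball $B(P,s_0)$ and dyadic annuli. By the area bound, each piece $A$ contributes at most $C(\int_A|\nabla f|^2)^{1/2}$. By (7.6), the pieces of radius at least $1/g$ contribute at most $C\sqrt R$ in total.

There are at most $C\log(1/\alpha)$ other pieces, and their total energy is at most $C/g$. By Cauchy–Schwarz and (7.5), they contribute at most
$$C\big(\log(1/\alpha)/g\big)^{1/2}=o(1).$$
Hence $c\le C\sqrt R$ for all small $R$, a contradiction. ∎
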